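\documentclass[leqno,12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Sphere theorems and weak curvatures]{Sphere theorems, weak curvatures and the sharp Sobolev exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a bounded domain of $\R^{n+1}$ is a ball if its boundary is locally the graph of a continuous $W^{2,2}$ function and has constant scalar curvature almost everywhere. No convexity or ellipticity is assumed. For the $k$-th mean curvature, under the usual sign conditions, the same conclusion holds in the class $W^{2,k}$. Both exponents are optimal. The main step shows that the mean curvature of a $W^{2,2}$ graph with uniformly positive scalar curvature cannot change sign, which extends a planar theorem of \v Sver\'ak to every dimension.
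\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the characterization of balls among bounded domains $\Om\subset\R^{n+1}$, $n\ge2$, whose curvatures exist only in a weak sense. Assume that $\partial\Om$ is locally the graph of a continuous function of class $W^{2,q}$, so that its $k$-th mean curvature $H_k$ is defined almost everywhere. We ask for which $q$ the equation
\begin{equation}\label{eq:main}
H_k=\text{constant}\quad\text{a.e. on }\partial\Om
\end{equation}
forces $\Om$ to be a ball.

For $k=2$, the case of constant scalar curvature, we give a complete answer: this happens if and only if $q\ge2$. For $3\le k\le n$ we show that the threshold is $q=k$ among the domains satisfying
\begin{equation}\label{eq:signs}
H_1\ge0,\ \dots,\ H_{k-1}\ge0\quad\text{a.e. on }\partial\Om .
\end{equation}

\medskip

For smooth domains the result is due to Alexandrov \cite{alex} when $k=1$, and to Ros \cite{ros2,rosk} when $k\ge2$; see also Korevaar \cite{kor} and Montiel \& Ros \cite{mr}. The case $k=1$ was extended to all sets of finite perimeter by Delgadino \& Maggi \cite{dm}. When $k\ge2$ the equation is fully nonlinear, and less is known. Versions formulated through curvature measures were proved by Schneider \cite{sch} for convex bodies, and by Hug \& Santilli \cite{hs} for sets of positive reach under a condition of the type \eqref{eq:signs}. The closest result to ours, and the best we know in the Sobolev scale, is that of Santilli \& Valentini \cite{sv}: a domain of class $W^{2,n}$ satisfying \eqref{eq:main} and \eqref{eq:signs} is a ball.

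Two questions are left open by that theorem. The first is whether the exponent $n$ can be lowered when $k<n$. The proof in \cite{sv} endows the normal bundle with the structure of a Legendrian cycle. This involves all the minors of the Hessian, up to the determinant, and thus ties the exponent to the dimension.

The second is whether \eqref{eq:signs} is needed. On a smooth connected hypersurface it is automatic: there is a point where all principal curvatures are positive, and by continuity their vector stays in one component of $\{H_k>0\}$. Both halves of this argument break down for weak curvatures. For $q<n$ the maximum principle that produces such points is not available, and a merely measurable curvature vector might jump between components. To our knowledge, for $k=2$ and $n\geq3$ the question was open even for domains of class $C^{1,1}$.

The exclusion of such jumps has been studied for the determinant. \v Sver\'ak \cite{sve} proved that a $W^{2,2}$ function of two variables with $\det\nabla^2\phi\ge\delta>0$ is locally convex or locally concave; see also \cite{lmp}. Guerra \& Tione \cite{gt} proved that, in any dimension, the Hessian of a $C^{1,1}$ function with $\det\nabla^2\phi\ge\delta$ has locally constant index. These results rest on topological properties of the gradient map, about which $H_2$ carries no information when $n\ge3$.

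\medskip

Our starting point is the approximation method of Antonini \cite{ant}. Instead of regularizing a function that describes $\Om$ globally, one mollifies the boundary charts, shifts them to one side, and glues the results by a partition of unity. The charts keep their reference systems, and the curvatures converge in $L^q$. We use this scheme to obtain the Minkowski formulas and a volume inequality without any reference to the normal bundle.

The new ingredient is to use the shifted, regularized charts as \emph{obstacles}. We span a graph of least area between a copy shifted upwards and a copy shifted downwards. Where it touches neither, it is minimal, so its scalar curvature is nonpositive. Since the scalar curvature of a graph is a divergence, this region must be very small. It turns out to be too small for the graph to pass from one obstacle to the other.

\subsection*{Plan of the paper}
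Section \ref{sec:not} fixes the notation, and Section \ref{sec:main} contains the statements and an outline of the proofs. In Section \ref{sec:aux} we regularize the charts and derive the integral formulas. Section \ref{sec:obs} treats the obstacle problem and its consequences, including Theorem \ref{thm:sign}. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}.

\section{Basic notation and definitions}\label{sec:not}

\begin{itemize}
\item Points of $\R^{n+1}$ are written $x=(x',x_{n+1})$. Open balls of $\R^{n+1}$ and $\R^n$ are denoted by $B_r(x)$ and $B'_r(x')$; the center is omitted when it is the origin.
\item $\rho_m$ is a nonnegative, radial mollifier on $\R^n$ with unit mass and support in $\overline{B'_{1/m}}$.
\item $\sigma_j$ is the $j$-th elementary symmetric function of $\kappa\in\R^n$, with $\sigma_0=1$, and $H_j=\sigma_j/\binom nj$. For a matrix, $\sigma_j$ is computed on the eigenvalues.
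\item $\Gamma_k$ is the component of $\{\sigma_k>0\}$ containing the vectors with positive entries. By G\aa rding's inequalities \cite{gar} (see also \cite{kor,mr}),
\begin{equation}\label{eq:gar}
H_1\ge H_2^{1/2}\ge\dots\ge H_k^{1/k}>0\quad\text{and}\quad \frac{\partial\sigma_k}{\partial\kappa_i}>0\qquad\text{in }\Gamma_k .
\end{equation}
\end{itemize}

\begin{definition}[$W^{2,q}$ domains]
Let $q\in[1,\infty)$. A bounded, connected open set $\Om\subset\R^{n+1}$ is a $W^{2,q}$ domain if every boundary point has a neighbourhood which, in suitable orthogonal coordinates, is a cylinder $K=B'_R\times(-\ell,\ell)$ such that
\[
\Om\cap K=\{x\in K: x_{n+1}<\phi(x')\}
\]
for a continuous function $\phi\in W^{2,q}(B'_R)$ with $|\phi|<\ell/2$. We call $\phi$ a local chart.
\end{definition}

Unlike in \cite{ant}, the charts are not required to be Lipschitz continuous.

\begin{definition}[Weak curvatures]
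For $\phi\in W^{2,1}_{loc}$ we set
\[
\omega=\sqrt{1+|\nabla\phi|^2},\qquad \nu=\frac{(-\nabla\phi,1)}{\omega},\qquad g=I+\nabla\phi\otimes\nabla\phi,\qquad \B=-\frac{g^{-1}\nabla^2\phi}{\omega}.
\]
The eigenvalues $\kappa_1,\dots,\kappa_n$ of the shape operator $\B$ are the principal curvatures of the graph, and $H_j=H_j(\kappa)$ is its $j$-th mean curvature.
\end{definition}

Thus $|\kappa_i|\le|\nabla^2\phi|/\omega$, the unit ball has $H_j=1$, and the scalar curvature is $2\sigma_2$.

A $W^{2,1}$ domain has finite perimeter, and $D\mathbf 1_\Om=-\nu\mu$, where the perimeter measure $\mu$ is given by $\omega\,dx'$ in each chart. On $\partial\Om$, ``almost everywhere'' refers to $\mu$.

As an endomorphism of $\nu^\perp$, the operator $\B$ is a.e.\ independent of the chart. Indeed, outside a set of arbitrarily small measure a chart agrees up to second order with a $C^2$ function \cite[Section 3.10]{zie}, and two $C^2$ hypersurfaces have second-order contact at $\mathcal H^n$-almost every common point.

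Finally, the Newton tensors are defined on $\nu^\perp$ by $T_0=I$ and $T_j=\sigma_jI-\B T_{j-1}$, and are extended to $\R^{n+1}$ by $T_j\nu=0$. They satisfy $\tr T_{j-1}=(n-j+1)\sigma_{j-1}$. On a smooth hypersurface $M$ they are divergence free \cite{rei}, whence
\begin{equation}\label{eq:reilly}
\int_M\tr(T_{j-1}DX)\,d\mathcal H^n=j\int_M\sigma_j\,X\cdot\nu\,d\mathcal H^n
\end{equation}
for every smooth vector field $X$ whose support meets $M$ in a compact set.

\section{Main results}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $2\le k\le n$.

\noindent (i) If $\Om\subset\R^{n+1}$ is a $W^{2,2}$ domain and $H_2$ is constant a.e.\ on $\partial\Om$, then $\Om$ is a ball.

\noindent (ii) If $\Om\subset\R^{n+1}$ is a $W^{2,k}$ domain satisfying \eqref{eq:main} and \eqref{eq:signs}, then $\Om$ is a ball.

\noindent (iii) There is a Lipschitz domain in $\R^{n+1}$, different from a ball, which is a $W^{2,q}$ domain for every $q\in[1,k)$ and satisfies $H_k=1$ and $H_1,\dots,H_{k-1}>0$ a.e.
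\end{theorem}

Part (ii) is contained in \cite{sv} when $k=n$, and lowers the exponent from $n$ to $k$ in the other cases. For $k=n$ the example in Part (iii) is the classical spindle of constant Gauss curvature. We do not know whether \eqref{eq:signs} can be dropped from Part (ii) when $k\ge3$.

Part (i) depends on the following local statement, in which the scalar curvature need not be constant and the function need not be continuous.

\begin{theorem}\label{thm:sign}
Let $U\subset\R^n$ be open and connected, $\phi\in W^{2,2}_{loc}(U)$ and $\delta>0$.

\noindent (i) If the graph of $\phi$ satisfies $\sigma_2(\kappa)\ge\delta$ a.e., then either $H_1>0$ a.e.\ or $H_1<0$ a.e.

\noindent (ii) If $\sigma_2(\nabla^2\phi)\ge\delta$ a.e., then either $\Delta\phi>0$ a.e.\ or $\Delta\phi<0$ a.e.
\end{theorem}

For $n=2$, Part (ii) is \v Sver\'ak's theorem. In every dimension it says that a $W^{2,2}$ solution of $\sigma_2(\nabla^2\phi)=1$ lies on a single elliptic branch of the equation. Mere positivity a.e.\ would not suffice, as the known example $\phi=x_1^3e^{x_2^2/2}$ shows near the origin: here $\sigma_2(\nabla^2\phi)=3x_1^4(2-x_2^2)e^{x_2^2}$.

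\medskip

\noindent\textbf{Outline of the proof.} Suppose that $H_k=1$ and that \eqref{eq:signs} holds. The convergence of the regularized charts in $W^{2,k}$ gives the Minkowski formulas, and hence $\mu(\partial\Om)\le(n+1)|\Om|$. The reverse inequality only needs $H_1\ge1$. We obtain it from a differential inequality for the distance function, tested against cut-off functions glued from the regularized charts. Equality identifies the ball.

For $k=2$ it remains to derive \eqref{eq:signs}, and we use two obstacle problems. The first proves Theorem \ref{thm:sign}, and replaces the continuity of the curvatures. The second shows that the constant in \eqref{eq:main} is positive, and replaces the existence of a point of positive curvature.

The examples of Part (iii) are invariant under $O(k)\times O(n+1-k)$ and come from an ordinary differential equation.

\section{Auxiliary results}\label{sec:aux}

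Let $\Om$ be a $W^{2,q}$ domain. Following \cite{ant}, given a chart $\phi$ and a ball $B'\Subset B'_R$, we set for large $m$
\begin{equation}\label{eq:reg}
\phi_m=\phi*\rho_m-\|\phi*\rho_m-\phi\|_{L^\infty(B')}-\frac1m\qquad\text{in }B'.
\end{equation}
Then $\phi_m\le\phi-1/m$, and $\phi_m\to\phi$ uniformly and in $W^{2,q}(B')$. By Vitali's theorem,
\begin{equation}\label{eq:conv}
G(\nabla\phi_m,\nabla^2\phi_m)\to G(\nabla\phi,\nabla^2\phi)\quad\text{in }L^1(B')
\end{equation}
whenever $G$ is continuous and $|G(p,A)|\le c(1+|p|+|A|^q)$. This applies to $\sigma_j$, $\omega\sigma_j$ and $\omega T_j$ for $0\le j\le\min\{q,n\}$.

We cover $\partial\Om$ by coordinate cylinders $K^1,\dots,K^N$ with charts $\phi^i$. We fix nonnegative functions $\xi_0\in C_c^\infty(\Om)$ and $\xi_i\in C^\infty_c(K^i)$ with $\sum_{i=0}^N\xi_i=1$ near $\overline\Om$. The ball $B'$ used to define $\phi^i_m$ is chosen to contain the projection of $\operatorname{supp}\xi_i$.

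\begin{lemma}[Minkowski formulas]\label{lem:mink}
If $1\le j\le\min\{q,n\}$ and $H_j=\lambda$ a.e.\ for a constant $\lambda$, then
\[
\int_{\partial\Om}H_{j-1}\,d\mu=\lambda(n+1)|\Om| .
\]
\end{lemma}

\begin{proof}
Write \eqref{eq:reilly} on the graph of $\phi^i_m$ with $X=\xi_i\,x$, where $x$ is the position vector with respect to a fixed origin. Let $m\to\infty$ by means of \eqref{eq:conv}, and sum over $i\ge1$. We get
\[
(n-j+1)\int_{\partial\Om}\sigma_{j-1}\,d\mu=j\int_{\partial\Om}\sigma_j\,x\cdot\nu\,d\mu,
\]
that is, $\int H_{j-1}\,d\mu=\int H_j\,x\cdot\nu\,d\mu$. Finally, $\int x\cdot\nu\,d\mu=(n+1)|\Om|$.
\end{proof}

The next lemma is the form of the inner approximation of \cite{ant} that we need. Gluing cut-off functions, rather than defining functions, makes a Lipschitz bound unnecessary.

\begin{lemma}\label{lem:inner}
There are $\chi_m\in C^\infty_c(\Om)$ with $0\le\chi_m\le1$, such that $\chi_m\to1$ pointwise in $\Om$ and $\limsup_m\int|\nabla\chi_m|\,dx\le\mu(\partial\Om)$.
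\end{lemma}

\begin{proof}
Let $\theta$ be smooth and nondecreasing, with $\theta=0$ on $(-\infty,0]$ and $\theta=1$ on $[1,\infty)$. In the coordinates of $K^i$ put $\theta^i_m(x)=\theta\big(m(\phi^i_m(x')-x_{n+1})\big)$, and define
\[
\chi_m=\xi_0+\sum_{i=1}^N\xi_i\,\theta^i_m .
\]
By \eqref{eq:reg}, $\chi_m$ has compact support in $\Om$ and tends to $1$ there. In $\Om$ we have
\[
\nabla\chi_m=\sum_{i=1}^N\xi_i\nabla\theta^i_m+\sum_{i=1}^N(\theta^i_m-1)\nabla\xi_i .
\]
The second sum tends to $0$ in $L^1(\Om)$. As for the first one,
\[
\int\xi_i|\nabla\theta^i_m|\,dx=\int_{B'}\int_0^1\xi_i\Big(x',\phi^i_m-\frac tm\Big)\theta'(t)\sqrt{1+|\nabla\phi^i_m|^2}\,dt\,dx'\longrightarrow\int\xi_i\,d\mu .\qedhere
\]
\end{proof}

We now turn an a.e.\ bound on the mean curvature into information at every boundary point.

\begin{lemma}\label{lem:touch}
Assume that $H_1\ge1$ a.e. Let $f$ be smooth near $p\in\partial\Om$, with $f(p)=0$, $\nabla f(p)\ne0$, and $f\ge0$ outside $\Om$. Then $\dv(\nabla f/|\nabla f|)(p)\ge n$.
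\end{lemma}

\begin{proof}
Suppose not. After adding $|x-p|^4$ to $f$, we may assume that $f\ge|x-p|^4$ outside $\Om$. Choose $B=B_r(p)$ with closure in a coordinate cylinder, so small that $Y=\nabla f/|\nabla f|$ is smooth and $\dv Y<n$ on $\overline B$. Set
\[
\psi=(r^4/2-f)_+,\qquad E_m=B\cap\{x_{n+1}>\phi_m(x')\}.
\]
For large $m$, the function $\psi$ vanishes near $\partial B\cap\overline{E_m}$.

Extend the normal $\nu_m$ of the graph of $\phi_m$ independently of $x_{n+1}$. Then $\dv\nu_m$ is the function $\sigma_1$ of that graph. The divergence theorem gives
\[
\int_{E_m}\dv\big(\psi(\nu_m-Y)\big)\,dx=-\int_{B\cap\partial E_m}\psi\,(1-Y\cdot\nu_m)\,d\mathcal H^n\le0 .
\]
On $\{\psi>0\}$ we have $\nabla\psi\cdot(\nu_m-Y)=|\nabla f|(1-Y\cdot\nu_m)\ge0$. Hence $\int_{E_m}\psi(\dv\nu_m-\dv Y)\,dx\le0$, and by \eqref{eq:conv}
\[
\int_{B\setminus\Om}\psi\,\big(nH_1(x')-\dv Y\big)\,dx\le0 .
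\]
This is impossible, since the bracket is positive and $\psi>0$ on a nonempty open subset of $B\setminus\overline\Om$.
\end{proof}

The following is a weak version of the Heintze--Karcher inequality used in \cite{rosk,mr}. We prove it by the classical method of Laplacian comparison for the distance function.

\begin{proposition}\label{prop:hk}
Let $\Om$ be a $W^{2,1}$ domain with $H_1\ge1$ a.e. Then $(n+1)|\Om|\le\mu(\partial\Om)$, and equality holds only if $\Om$ is a unit ball.
\end{proposition}

\begin{proof}
Let $d=\operatorname{dist}(\cdot,\R^{n+1}\setminus\Om)$. Fix $y\in\Om$, let $t=d(y)$, let $p\in\partial\Om$ be a nearest point, and put $e=(y-p)/t$. Lemma \ref{lem:touch} with $f(x)=|x-y|-t$ gives $t\le1$.

Fix $R>1$, and let $h$ be a smooth function touching $d$ from below at $y$. Since $h(x)\le|x-p|$ with equality at $y$, we have $\nabla h(y)=e$ and $\partial^2_{ee}h(y)\le0$. Define
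\[
\Phi(x)=y+\Big(1-\frac tR\Big)(x-p),\qquad f(x)=|\Phi(x)-x|-h(\Phi(x)).
\]
If $x\notin\Om$ is near $p$, then $h(\Phi(x))\le d(\Phi(x))\le|\Phi(x)-x|$, so $f(x)\ge0$. Since $\Phi(x)-x=te-\frac tR(x-p)$, we also have $f(p)=0$ and $\nabla f(p)=-e$. Lemma \ref{lem:touch} yields
\[
\frac{nt}{R^2}-\Big(1-\frac tR\Big)^2\big(\Delta h-\partial^2_{ee}h\big)(y)\ge n\ge\frac nR,
\]
and therefore $(R-t)\Delta h(y)\le-n$.

If a smooth function $\varphi$ touches $(R-d)^2/2$ from above at $y$, we may take $h=R-\sqrt{2\varphi}$, and find
\[
\Delta\varphi(y)=|\nabla h(y)|^2-(R-t)\Delta h(y)\ge n+1 .
\]
Thus $(R-d)^2/2-|x|^2/2$ is subharmonic in $\Om$. Letting $R\to1$, we see that the Laplacian of $u=(1-d)^2/2$ is a measure with $\Delta u\ge n+1$. Since $|\nabla u|\le1$, Fatou's lemma and Lemma \ref{lem:inner} give
\[
(n+1)|\Om|\le\Delta u(\Om)\le\liminf_{m\to\infty}\Big(-\int\nabla\chi_m\cdot\nabla u\,dx\Big)\le\mu(\partial\Om).
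\]

In the case of equality, $\Delta u=n+1$, so $u$ is smooth. Taking the Laplacian of the identity $|\nabla u|^2=2u$ gives $|\nabla^2u|^2=n+1$, whence $|\nabla^2u-I|^2=0$. It follows that $u=|x-x_0|^2/2$ for some $x_0$. Since $u<1/2$ in $\Om$ and $u=1/2$ on $\partial\Om$, we conclude that $\Om=B_1(x_0)$.
\end{proof}

\section{Obstacles and ellipticity}\label{sec:obs}

In this section all functions depend on $n$ variables, and we drop the primes. We denote by $\T$ a flat $n$-dimensional torus; integrals are taken with respect to Lebesgue measure.

Let $\Psi$ be a smooth function on $\R^n$ with $0<\nabla^2\Psi\le I$, and let $V=\nabla\Psi$. For $w\in W^{2,2}$ we set
\[
S[w]=D\big(V(\nabla w)\big)=\nabla^2\Psi(\nabla w)\nabla^2w,\qquad \M w=\tr S[w],\qquad \Sigma[w]=\sigma_2(S[w]).
\]
If $\Psi(p)=\sqrt{1+|p|^2}$, then $S=-\B$. If $\Psi(p)=|p|^2/2$, then $S$ is the Hessian. In general $S[w]$ has real eigenvalues, so that
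\begin{equation}\label{eq:newton}
2\Sigma[w]=(\M w)^2-\tr\big(S[w]^2\big)\le(\M w)^2 .
\end{equation}

We need two elementary inequalities. If $Q=(V(p)-V(\bar p))\cdot(p-\bar p)$, then
\begin{equation}\label{eq:mono}
|V(p)-V(\bar p)|^2\le Q,\qquad\text{and}\qquad |p-\bar p|\le c(\Lambda)\big(Q+\sqrt Q\big)\quad\text{if }|\bar p|\le\Lambda .
\end{equation}
The first holds because $V(p)-V(\bar p)=A(p-\bar p)$ with $A$ symmetric and $0\le A\le I$. For the second, integrate $\nabla^2\Psi$ over the part of the segment $[\bar p,p]$ lying within distance $1$ of $\bar p$. This bounds $Q$ from below by a positive multiple of $\min\{|p-\bar p|,|p-\bar p|^2\}$.

For $X,Y\in W^{1,2}(\T;\R^n)$ let $P(X,Y)=\dv X\dv Y-\tr(DX\,DY)$, so that $2\Sigma[w]=P(V(\nabla w),V(\nabla w))$. For smooth fields, $P(X,Y)=\dv(X\dv Y-DY\,X)$. By density, for every $\zeta\in C^\infty(\T)$,
\begin{align}
\int\zeta P(X,Y)&=\int\nabla\zeta\cdot(DY\,X-X\dv Y),\label{eq:null1}\\
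\int\zeta P(X,X)&=-\int\nabla^2\zeta\,X\cdot X-2\int(\nabla\zeta\cdot X)\dv X,\label{eq:null2}
\end{align}
where \eqref{eq:null2} follows from \eqref{eq:null1} by a further integration by parts.

\subsection{The double obstacle problem}
The next lemma follows from the standard penalization method; see \cite{ks}. We include the proof because $\M$ need not be uniformly elliptic.

\begin{lemma}\label{lem:obs}
Let $\psi^-<\psi^+$ be smooth functions on $\T$, and let $t\ge0$ satisfy $\psi^-\le t$ and $\psi^+\ge-t$. Then there is a Lipschitz function $w\in W^{2,2}(\T)$ such that $\psi^-\le w\le\psi^+$, $|w|\le t$, and
\[
\M w\ge0\ \text{ a.e. in }\{w>\psi^-\},\qquad \M w\le0\ \text{ a.e. in }\{w<\psi^+\}.
\]
\end{lemma}

\begin{proof}
Let $L>0$ be a Lipschitz constant for $\psi^\pm$. Adding $(|p|-L)_+^2$ to $\Psi$ makes $V$ Lipschitz and strongly monotone, and does not alter $\M$ on $L$-Lipschitz functions. With this modification, minimizing a strictly convex, coercive functional on $W^{1,2}(\T)$ gives a weak solution of
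\[
\M w_j=\beta_j(x,w_j),\qquad \beta_j(x,r)=j(r-\psi^+(x))_+-j(\psi^-(x)-r)_++r/j .
\]
Since $\beta_j$ is strictly increasing in $r$, the comparison principle holds.

Comparison with the constants $\pm t$ gives $|w_j|\le t$. Comparison with $\psi^\pm\pm c/j$, where $c$ is large and independent of $j$, gives $\psi^--c/j\le w_j\le\psi^++c/j$. In particular $\M w_j$ is uniformly bounded. Moreover $\beta_j(x+y,r)\le\beta_j(x,r+L|y|)$, so $w_j(\cdot+y)+L|y|$ is a supersolution for each $y$. Hence $w_j$ is $L$-Lipschitz.

By difference quotients, $w_j$ is bounded in $W^{2,2}(\T)$. A subsequence converges uniformly, and weakly in $W^{2,2}$, to an $L$-Lipschitz function $w$, and $\M w_j\rightharpoonup\M w$. On a compact subset of $\{w>\psi^-\}$ we have $\M w_j\ge-t/j$ for large $j$. This gives the first inequality, and the second is symmetric.
\end{proof}

We shall use repeatedly that the first and second derivatives of $w$ agree with those of $\psi^\pm$ a.e.\ on $\{w=\psi^\pm\}$.

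\subsection{Proof of Theorem \ref{thm:sign}}
We prove that if $\Sigma[\phi]\ge\delta$ a.e.\ in $U$, then $v=\operatorname{sign}\M\phi$ is constant. This covers both parts. Note that $|\M\phi|\ge\sqrt{2\delta}$ by \eqref{eq:newton}.

It suffices to work in an open cube $C\Subset U$. Fix $\eta\in C_c^\infty(U)$ with $0\le\eta\le1$ and $\eta=1$ on $C$. After multiplying $\phi$ by a cut-off function equal to $1$ near $\operatorname{supp}\eta$, we regard $\phi$ and $\eta$ as functions on a large torus $\T$. Put $\e=\e_j=1/j$, and choose mollifications $\phi_j=\phi*\rho_{m_j}$ such that
\begin{equation}\label{eq:choice}
\phi_j\to\phi\ \text{ in }W^{2,2}(\T),\qquad \|\Sigma[\phi_j]-\Sigma[\phi]\|_{L^1(\T)}\le\e_j .
\end{equation}
Let $w$ be given by Lemma \ref{lem:obs} with $\psi^\pm=\phi_j\pm\e$ and any admissible $t$. Omitting the index $j$, define
\[
z=w-\phi_j,\quad E=\{|z|<\e\},\quad Y=V(\nabla\phi_j),\quad Z=V(\nabla w)-Y,\quad Q=Z\cdot\nabla z .
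\]
Almost everywhere outside $E$ we have $Z=0$, $\M w=\M\phi_j$ and $\Sigma[w]=\Sigma[\phi_j]$. In $E$ we have $\M w=0$, and so $\Sigma[w]\le0$ by \eqref{eq:newton}. Consequently,
\begin{equation}\label{eq:key}
\dv Z=-\mathbf 1_E\,\M\phi_j,\qquad 2P(Z,Y)+P(Z,Z)=2\Sigma[w]-2\Sigma[\phi_j]\le-2\Sigma[\phi_j]\,\mathbf 1_E .
\end{equation}
Set
\[
I=\int_E\eta^4,\qquad J=\int_\T\eta^2Q,\qquad \alpha=\Big(\int_E\eta^2|\nabla^2\phi_j|^2\Big)^{1/2}.
\]
The quantities $I$ and $\alpha$ are bounded. Below, $c$ denotes constants independent of $j$.

\medskip
\noindent\textbf{Claim 1.} As $j\to\infty$, we have $I=o(\e^{2/3})$ and $J=O(\e^{4/3})$.

Multiply the inequality in \eqref{eq:key} by $\zeta=\eta^4$ and apply \eqref{eq:null1}--\eqref{eq:null2}. Since $|DY|+|\dv Z|\le c|\nabla^2\phi_j|$ and $|\nabla\zeta|+|\nabla^2\zeta|\le c\eta^2$, we get
\[
\int_E\eta^4\,\Sigma[\phi_j]\le c\int_E\eta^2\big(|Z||\nabla^2\phi_j|+|Z|^2\big).
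\]
By \eqref{eq:choice} the left-hand side is at least $\delta I-\e$, and $|Z|^2\le Q$ by \eqref{eq:mono}. Thus
\begin{equation}\label{eq:I}
I\le c\big(\alpha J^{1/2}+J+\e\big).
\end{equation}
Next, we integrate by parts and use $|z|\le\e$ and \eqref{eq:key}:
\[
J=-\int\eta^2z\dv Z-2\int\eta z\,\nabla\eta\cdot Z\le c\,\e\int_E\eta^2|\nabla^2\phi_j|+c\,\e J^{1/2}.
\]
The last integral is at most $cI^{1/2}$, so that
\begin{equation}\label{eq:J}
J\le c\big(\e I^{1/2}+\e^2\big).
\end{equation}
In particular $J\le c\e$. Inserting \eqref{eq:J} into \eqref{eq:I} gives $I\le c(\e^{1/2}I^{1/4}+\e)$. Hence $I\le c\e^{2/3}$ by Young's inequality, and then $J\le c\e^{4/3}$.

Since $I\to0$, the bounded functions $\mathbf 1_E\eta^2$ tend to zero in measure. The functions $|\nabla^2\phi_j|^2$ are equi-integrable, so $\alpha\to0$. Now \eqref{eq:I} gives $I=o(\e^{2/3})$.

\medskip
\noindent\textbf{Claim 2.} The Lipschitz functions $v_j=z/\e$ converge to $v$ in $L^1(C)$.

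By Lemma \ref{lem:obs}, $\M\phi_j=\M w\ge0$ a.e.\ on $\{v_j=1\}$, and $\M\phi_j\le0$ a.e.\ on $\{v_j=-1\}$. Thus $v_j=v$ at almost every point of $C\setminus E$ where $|\M\phi_j-\M\phi|<\sqrt{2\delta}$. The claim follows, since $|C\cap E|\le I\to0$, $\M\phi_j\to\M\phi$ in measure, and $|v_j|\le1$.

\medskip
We can now conclude. As $Q=0$ a.e.\ outside $E$, Claim 1 gives
\[
\frac1\e\int_C\big(Q+\sqrt Q\big)\le\frac{J+(IJ)^{1/2}}{\e}\longrightarrow0 .
\]
By Fubini's theorem, we may pass to a subsequence such that, for almost every segment $\gamma$ crossing $C$ parallel to a coordinate axis,
\[
\frac1\e\int_\gamma\big(Q+\sqrt Q\big)\to0,\qquad v_j\to v\ \text{ in }L^1(\gamma),\qquad \nabla\phi_j\to\nabla\phi\ \text{ in }W^{1,2}(\gamma).
\]
By the last property, $\nabla\phi_j$ is bounded on $\gamma$ uniformly in $j$. The second inequality in \eqref{eq:mono} then shows that $\int_\gamma|\nabla v_j|\to0$, so $v$ is a.e.\ constant on $\gamma$. Therefore all distributional derivatives of $v$ vanish in $C$. \qed

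\subsection{A maximum principle}
A different choice of obstacles shows that graphs with nonpositive scalar curvature have no caps.

\begin{proposition}\label{prop:max}
Let $\phi$ be continuous and of class $W^{2,2}$ near $0\in\R^n$, and assume that its graph satisfies $H_2\le0$ a.e. Then there is no $p_0\in\R^n$ for which $\phi(x)-p_0\cdot x$ has a strict local maximum at $0$.
\end{proposition}

\begin{proof}
Suppose that there is one. We may assume that $\phi(0)=0$, that the hypotheses hold near $\overline{B_{2r}}$, and that $\phi(x)-p_0\cdot x<0$ on $\overline{B_{2r}}\setminus\{0\}$. We use $\Psi(p)=\sqrt{1+|p+p_0|^2}$, so that $-S[w]$ is the shape operator of the graph of $w+p_0\cdot x$.

Take a torus $\T$ containing disjoint balls $B_{4r}$ and $B_{4r}(x_0)$. Let $\eta\in C^\infty_c(B_{2r})$ satisfy $0\le\eta\le1$ and $\eta=1$ near $\overline{B_r}$. If $t>0$ is small, the function
\[
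\psi=\eta\,(\phi-p_0\cdot x)-(1-\eta)+t
\]
satisfies $\psi\le\psi(0)=t$ on $\T$, and $\psi\le-2t$ outside $B_r$. For large $m$, its mollification $\psi_m=\psi*\rho_m$ satisfies $\psi_m\le t$ on $\T$, and $\psi_m<-t$ outside $B_r$. Hence Lemma \ref{lem:obs} applies to
\[
\psi^-(x)=\psi_m(x),\qquad \psi^+(x)=-\psi_m(x_0-x).
\]
Let $w_m$ be the resulting function. Since $|w_m|\le t$, the lower contact set lies in $B_r$ and the upper one in $B_r(x_0)$. Let $E_m$ be the complement of the two contact sets.

We have $\Sigma[\psi^+](x)=\Sigma[\psi_m](x_0-x)$, and $\Sigma[\psi_m]\to\Sigma[\psi]\le0$ in $L^1(B_r)$. Also, $\int_\T\Sigma[w_m]=0$ by \eqref{eq:null1}, and $\M w_m=0$ in $E_m$. Therefore
\begin{equation}\label{eq:flat}
\int_{E_m}\tr\big(S[w_m]^2\big)=2\int_{\T\setminus E_m}\Sigma[w_m]\le4\int_{B_r}\big(\Sigma[\psi_m]\big)_+\longrightarrow0 .
\end{equation}

In $B_{4r}\setminus\overline{B_r}$ the functions $w_m+p_0\cdot x$ are uniformly bounded, Lipschitz weak solutions of the minimal surface equation. They are thus smooth, and by the interior gradient estimate \cite[Section 16.2]{gil} their gradients are uniformly bounded in the annulus $A=B_{3r}\setminus\overline{B_{2r}}$. On $A$ the quantities $\tr(S[w_m]^2)$ and $|\nabla^2w_m|^2$ are then comparable. So \eqref{eq:flat} shows that the fields $X_m=V(\nabla w_m)$ satisfy $DX_m\to0$ in $L^2(A)$.

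Let $\overline X_m$ be the mean of $X_m$ on $A$, and let $\zeta\in C^\infty_c(B_{3r})$ equal $1$ on $B_{2r}$. In $B_{4r}$ the function $\M w_m$ is nonpositive and vanishes outside $B_r$. By Poincar\'e's inequality on the connected set $A$,
\[
\int_{B_r}|\M w_m|=-\int\zeta\dv X_m=\int_A\nabla\zeta\cdot(X_m-\overline X_m)\longrightarrow0 .
\]
The same argument applies around $x_0$, so $\M w_m\to0$ in $L^1(\T)$. It follows that
\[
\int_\T\big(V(\nabla w_m)-V(0)\big)\cdot\nabla w_m=-\int_\T w_m\,\M w_m\longrightarrow0,
\]
and $\nabla w_m\to0$ in $L^1(\T)$ by \eqref{eq:mono}. For large $m$, however, $w_m\ge t/2$ on a fixed neighbourhood of $0$, and $w_m\le-t/2$ on a fixed neighbourhood of $x_0$. This contradicts Poincar\'e's inequality on $\T$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We begin with Part (ii), which is used in Part (i).

\subsection{Constant $k$-th mean curvature}
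With Section \ref{sec:aux} at hand, we can follow the scheme of Ros \cite{rosk}. Let $H_k=\lambda$ a.e. By Lemma \ref{lem:mink} and \eqref{eq:signs}, $\lambda\ge0$. If $\lambda=0$, the same lemma gives successively $H_{k-1}=0,\dots,H_0=0$ a.e., which is absurd. After a dilation we may thus assume that $\lambda=1$.

At almost every point,
\[
H_k\big(\kappa+(t,\dots,t)\big)=\sum_{j=0}^k\binom kjH_j(\kappa)\,t^{k-j}>0\quad\text{for all }t\ge0,
\]
so that $\kappa\in\Gamma_k$. By \eqref{eq:gar}, $H_1\ge1$ and $H_{k-1}\ge1$ a.e. Lemma \ref{lem:mink} and Proposition \ref{prop:hk} now give
\[
\mu(\partial\Om)\le\int_{\partial\Om}H_{k-1}\,d\mu=(n+1)|\Om|\le\mu(\partial\Om).
\]
Hence equality holds in Proposition \ref{prop:hk}, and $\Om$ is a ball.

\subsection{Constant scalar curvature}
Let $\Om$ be a $W^{2,2}$ domain with $H_2=\lambda$ a.e. We first show that $\lambda>0$.

The support function of $\overline\Om$ is differentiable almost everywhere. Hence we can choose a unit vector $e$ which is not horizontal in any of the cylinders $K^1,\dots,K^N$, and such that $x\cdot e$ attains its maximum over $\overline\Om$ at a single point $p\in\partial\Om$. Work in a cylinder containing $p$. The points just below $p$ belong to $\Om$, so the last component of $e=(e',e_{n+1})$ is positive. Thus $\phi(x')+e'\cdot x'/e_{n+1}$ has a strict maximum at $p'$, and Proposition \ref{prop:max} rules out $\lambda\le0$.

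Let $M$ be one of the finitely many components of $\partial\Om$. By the Jordan--Brouwer theorem, $M$ is the common boundary of the two components of its complement. The bounded one, $G$, is a $W^{2,2}$ domain, with the same charts up to reflection. As $H_2$ does not depend on the orientation, $H_2=\lambda$ on $\partial G$.

By Theorem \ref{thm:sign} and the connectedness of $M$, the mean curvature of $\partial G$ has constant sign. By Lemma \ref{lem:mink} its integral equals $\lambda(n+1)|G|>0$, so the sign is positive. Part (ii) shows that $G$ is a ball, necessarily of radius $\lambda^{-1/2}$.

Thus $\partial\Om$ is a finite union of disjoint spheres of equal radius. These cannot be nested, so the bounded components of $\R^{n+1}\setminus\partial\Om$ are balls. Since $\Om$ is one of them, Part (i) is proved.

\subsection{Optimality of the exponent}
Write $\R^{n+1}=\R^k\times\R^{n+1-k}$, with points $(x,y)$, and let $r=|x|$, $s=|y|$. A curve in the quadrant $\{r,s>0\}$ with unit normal $(\nu_r,\nu_s)$ generates a hypersurface. Its principal curvatures are the curvature $\kappa_0$ of the curve, $a=\nu_r/r$ with multiplicity $k-1$, and $b=\nu_s/s$ with multiplicity $n-k$. Along the curve,
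\begin{equation}\label{eq:frenet}
d\nu_r=\kappa_0\,dr,\qquad d\nu_s=\kappa_0\,ds .
\end{equation}

Let $\hat\sigma_j(a,b)$ denote the symmetric functions of the last $n-1$ curvatures. For $a,b>0$, the equation $H_k=1$ reads
\[
\kappa_0=\Theta(a,b):=\frac{\binom nk-\hat\sigma_k(a,b)}{\hat\sigma_{k-1}(a,b)} .
\]
The resulting curvature vector lies in $\Gamma_k$, because $\sigma_k$ stays positive when $\kappa_0$ is increased. By \eqref{eq:gar}, it has $H_1,\dots,H_{k-1}>0$, and moreover $\Theta_a<0$ and $\Theta_b\le0$. Every monomial of $\hat\sigma_k$ contains a factor $b$, so that
\begin{equation}\label{eq:lower}
\Theta(a,b)\ge-(n-k)\,b .
\end{equation}

In terms of $\tau=\log s$, the curve must solve
\[
\dot s=s,\qquad \dot r=-\frac{bs^2}{\sqrt{1-b^2s^2}},\qquad \dot b=\Theta(a,b)-b,\qquad\text{where } a=\frac{\sqrt{1-b^2s^2}}{r}.
\]
For $a_0$ near $1$ there is a unique $b_0$ near $1$ with $\Theta(a_0,b_0)=b_0$, and $b_0<1$ if $a_0>1$. The point $(s,r,b)=(0,1/a_0,b_0)$ is an equilibrium, with eigenvalues $1$, $0$ and $\Theta_b-1<0$. It has a one-dimensional strong unstable manifold, tangent to the $s$-direction and depending continuously on $a_0$; see \cite{hps}. We take its branch with $s>0$. For $a_0=1$ this is the circle $r=\sqrt{1-s^2}$, $b=1$.

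Fix $\e=1/(2n+4)$. If $a_0>1$ is close enough to $1$, continuous dependence shows that the curve reaches $r=\e$, with $a,b>0$ along the way and $\nu_r\le2\e$ at that point. We claim that, as long as $r>0$ and $0<\nu_r<1$,
\begin{equation}\label{eq:order}
\Theta\le b\le b_0<1<a_0\le a .
\end{equation}
Consider the maximal interval $(-\infty,\tau_1)$ on which, in addition, $a>\Theta$. By \eqref{eq:frenet}, $r\dot a=(\Theta-a)\dot r>0$ there. The function $F=\Theta-b$ tends to $0$ as $\tau\to-\infty$ and satisfies
\[
\dot F=\Theta_a\,\dot a+(\Theta_b-1)F .
\]
It decreases wherever it is positive, and hence $\dot b=F\le0$. This gives \eqref{eq:order} on $(-\infty,\tau_1)$. In particular $a-\Theta\ge a_0-b_0$, so the condition $a>\Theta$ is never lost, and the claim follows.

By \eqref{eq:lower} and \eqref{eq:order}, $|\kappa_0|\le n$. For $r\le\e$ we use $r$ as a parameter. Then \eqref{eq:frenet} and \eqref{eq:order} give
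\[
a_0r\le\nu_r\le(n+2)\e=\tfrac12 .
\]
The solution therefore continues to all $r\in(0,\e]$. The whole curve is a graph $s=h(r)$ over $(0,1/a_0)$, with $h\in C^{1,1}([0,\e])$ and $h(0)>0$. Define
\[
\Om=\{(x,y):|x|<1/a_0,\ |y|<h(|x|)\}.
\]

The boundary is smooth where $x\neq0$ and $y\ne0$, and there it satisfies the required curvature conditions. Near $\{y=0\}$ it is given by $|x|=r(|y|)$, where $r'(0)=0$ and $r''$ is bounded, so it is of class $C^{1,1}$. Near a boundary point with $x=0$, after a rotation in $y=(y',y_{n+1-k})$, it is the graph
\[
y_{n+1-k}=\sqrt{h(|x|)^2-|y'|^2}.
\]
This function is Lipschitz, and its second derivatives are $O(1/|x|)$ outside a subspace of codimension $k\ge2$. It thus belongs to $W^{2,q}$ for every $q<k$.

Finally, $\kappa_0<a$ by \eqref{eq:order}, so $\Om$ is not a ball. This proves Part (iii). \qed

\end{document}
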